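\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,natbib}

\newcommand{\Expect}[1]{\mathbb{E}\left[#1\right]}
\newcommand{\Prob}[1]{\mathbb{P}\left[#1\right]}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Ltwo}[1]{\left\|#1\right\|_{L^2}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\title{Central limit theorems for products of independent and non-identically distributed random matrices in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the central limit theorem for the logarithm of the norm of a product of independent, non-identically distributed random matrices in $\SL(d,\R)$, for every $d\geq2$. The laws range over a compact set and must not move any finite collection of subspaces, or any ellipsoid, deterministically. No gap between singular values is assumed. A uniform logarithmic moment of any order greater than two is enough, while order two is not. The result is derived from a vector-valued central approximation theorem, in which a condition of Lindeberg type is both necessary and sufficient, and which also covers the full vector of singular values.
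\end{abstract}

\section{Introduction}\label{sec:intro}

Let $T_n=g_n\cdots g_1$ be a product of independent random matrices. When the factors are identically distributed, the fluctuations of $\log\|T_n\|$ are well understood. Asymptotic normality was shown by \citet{FK} for positive matrices, by \citet{Tut} for laws with densities, and by \citet{LeP} under irreducibility, proximality and an exponential moment. \citet{GR} and \citet{GG} treated the whole vector of singular values, and \citet{BQ} reduced the moment hypothesis to a second logarithmic moment. The general results rest on stationary measures on projective space and on gaps between Lyapunov exponents.

These tools are lost when the law of $g_j$ varies with $j$. \citet{Gold} proved exponential growth in such a setting. \citet{GK} proved a law of large numbers in $\SL(d,\R)$ for laws ranging over a compact set, under two non-degeneracy hypotheses which they call the measures condition and the spaces condition. The work closest to ours is the central limit theorem of \citet{GKM}. It concerns $d=2$ and, in its 2024 version, assumes a uniform logarithmic moment of order greater than nine. That paper leaves open the case $d\geq3$ and the correct order of the moment. The apparent obstacle in higher dimensions is the lack of a non-stationary counterpart to simplicity of the Lyapunov spectrum. We know of no earlier result for $d\geq3$ that does without densities, positivity or a contraction hypothesis.

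This paper answers both questions. Assume the conditions of \citeauthor{GK}, or the weaker conditions (S) and (C) of Section~\ref{sec:basic}, together with a uniform bound on $\Expect{(\log\|g_j\|)^\gamma}$ for some $\gamma>2$. Theorem~\ref{thm:clt} shows that, in every dimension, the variance $s_n^2$ of $\log\|T_n\|$ is of exact order $n$ and
\[
\frac{\log\|T_n\|-\Expect{\log\|T_n\|}}{s_n}\quad\overset{d}{\longrightarrow}\quad N(0,1)\,.
\]
This can fail for $\gamma=2$. Simplicity of the spectrum plays no part, and it is false for some of the products covered.

Our plan comes from the study of non-identically distributed Fr\'echet means by \citet{KL}. They compare a nonlinear statistic with a sum of independent vectors, and compare that sum with a \emph{moving} Gaussian law, normalizing only by the trace of the covariance matrix. The covariance is then free to oscillate or to degenerate, and Lindeberg's condition is the exact requirement for the Gaussian approximation of the sum. This suits matrix products, where we have no control of the covariance matrix beyond its trace. We use the trace as a clock with which to cut the product into independent blocks. The outcome is a Lindeberg central approximation theorem (Theorem~\ref{thm:lindeberg}) with a Feller converse (Theorem~\ref{thm:feller}). These need only condition (S), finite second moments and divergence of the variance.

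Section~\ref{sec:additive} shows that $\log\|\cdot\|$ is additive along the product up to errors bounded in probability. Approximate additivity as a route to normality is familiar from \citet{MS} and \citet{GKM}; the point here is that it can be obtained and used without any contraction. Section~\ref{sec:spread} shows that the fluctuations must grow, by means of a rigidity statement. Section~\ref{sec:interlude} collects two facts which do not involve matrices. Section~\ref{sec:clt} proves the main theorems and ends with special cases and examples.

\section{Basic definitions and notation}\label{sec:basic}

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\Expect{H\,;\,A}$ for the expectation of $H$ over an event $A$. For $g\in\SL(d,\R)$ and a unit vector $x$,
\begin{equation}\label{eq:step}
-(d-1)\log\|g\|\quad\leq\quad\log|gx|\quad\leq\quad\log\|g\|\,.
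\end{equation}

Fix $d\geq2$ and a weakly compact set $\K$ of probability measures on $\SL(d,\R)$. By Prokhorov's theorem $\K$ is uniformly tight. A \emph{$\K$-product of length $n$} is a product $g_n\cdots g_1$ of independent matrices with laws $\mu_1,\ldots,\mu_n\in\K$. For a window $J=(i,j]$ of indices put
\[
T_J=T_{ij}=g_j\cdots g_{i+1}\,,\qquad \xi_J=\xi_{ij}=\log\|T_{ij}\|\,,
\]
and abbreviate $T_n=T_{0n}$, $\xi_n=\xi_{0n}$. Each $T_{ij}$ is itself a $\K$-product. Our two hypotheses are as follows.
\begin{description}
\item[(S)] For some $\ell$, no $\K$-product $T$ of length $\ell$ satisfies $T\W=\W'$ almost surely, where $\W$, $\W'$ are non-random finite non-empty collections of proper non-zero subspaces of $\R^d$.
\item[(C)] For some $\ell$, no $\K$-product $T$ of length $\ell$ satisfies $TPT^\top=P'$ almost surely, where $P$, $P'$ are non-random positive-definite matrices.
\end{description}
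The spaces condition of \citet{GK} forbids any $\mu\in\K$ to map one finite union of proper subspaces deterministically onto another, so it implies (S) with $\ell=1$. Their measures condition forbids any $\mu\in\K$ to map one probability measure on projective space deterministically onto another. It implies (C) with $\ell=1$, as one sees from the law of the direction of an $N(0,P)$ vector. When $d=2$ it also implies (S).

Passing to orthogonal complements shows that (S) also holds for the set $\K^\top$ of transposed laws. The transpose of a $\K$-product is a $\K^\top$-product.

The concentration function of a real random variable is
\[
Q(\xi,\lambda)=\sup_c\Prob{|\xi-c|\leq\lambda}\,.
\]
Distances between laws are measured by the truncated Wasserstein distance $\widetilde W_1(U,V)=\inf\Expect{1\wedge|U-V|}$, with the infimum over all couplings. It metrizes weak convergence.

\section{Approximate additivity of the logarithmic norm}\label{sec:additive}

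In this section we assume (S), and no moments. The first lemma adapts the maximal mass argument of \citet{Fur}; a non-stationary statement of the same kind appears in \citet{GK}.

\begin{lemma}\label{lem:hyperplane}
For each $\varepsilon>0$ there are $\delta>0$ and $m$ such that, for every $\K$-product $T$ of length at least $m$ and all unit vectors $x$, $f$,
\[
\Prob{|\langle f,Tx\rangle|<\delta|Tx|}\quad\leq\quad\varepsilon\,.
\]
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the set of sequences $(\mu_j,\nu_j)_{j\leq0}$ in which $\mu_j\in\K$ and the $\nu_j$ are probability measures on projective space with $\nu_j=\mu_j*\nu_{j-1}$. This set is compact, and is preserved by deleting the last term and re-indexing.

Suppose the lemma fails. Then there are counterexamples with a fixed $\varepsilon$, lengths $n\to\infty$ and $\delta\to0$. Consider the laws of the directions of $T_{n+j}x$, for $j\leq0$, and take a diagonal subsequence along which these laws, the laws of the factors and $f$ all converge. We obtain an element of $\mathcal S$ with $\nu_0(f^\perp)\geq\varepsilon$.

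Let $k<d$ be the least dimension of a subspace charged by $\nu_0$ for some element of $\mathcal S$. Let $w>0$ be the supremum of $\nu_0(W)$ over $\mathcal S$ and over $k$-dimensional subspaces $W$. It is attained, since $(\nu,W)\mapsto\nu(W)$ is upper semicontinuous. For a maximizing sequence let $\W_j$ be the collection of $k$-dimensional $W$ with $\nu_j(W)=w$. Distinct members of $\W_j$ meet in $\nu_j$-null sets, so $\W_j$ has at most $1/w$ members. If $W\in\W_j$ then
\[
w\quad=\quad\int\nu_{j-1}(g^{-1}W)\,\mu_j(dg)\,,
\]
and the integrand is at most $w$. Hence $g^{-1}\W_j\subseteq\W_{j-1}$ for $\mu_j$-almost every $g$. The $\W_j$ are therefore non-empty, and their cardinality is eventually constant as $j\to-\infty$. From then on $g\W_{j-1}=\W_j$ almost surely, contrary to (S).
\end{proof}

For a unit vector $x$ put $\Delta(x,T)=\log\|T\|-\log|Tx|\geq0$.

\begin{lemma}\label{lem:align}
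For each $\varepsilon>0$ there is $L(\varepsilon)>0$ with the following property. For every $\K$-product $T$, unit vector $x$ and non-random matrix $h\neq0$, each of the non-negative variables
\[
\Delta(x,T)\,,\qquad\Delta(x,T^\top)\,,\qquad\log\frac{\|T\|\,\|h\|}{\|Th\|}\,,\qquad\log\frac{\|h\|\,\|T\|}{\|hT\|}
\]
exceeds $L(\varepsilon)$ with probability at most $\varepsilon$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:hyperplane} to $\K^\top$, with $\varepsilon/d$ in place of $\varepsilon$, and to the standard basis $e_1,\ldots,e_d$. If $T$ has length at least $m$ then, with probability at least $1-\varepsilon$,
\[
|Tx|^2=\sum_a\langle x,T^\top e_a\rangle^2\quad\geq\quad\delta^2\sum_a|T^\top e_a|^2\quad\geq\quad\delta^2\|T\|^2\,.
\]
For shorter products use \eqref{eq:step} and the tightness of $\K$. This deals with $\Delta(x,T)$. If $v$ is a unit vector with $|hv|=\|h\|$, then the third variable is at most $\Delta(hv/|hv|,T)$. The other two follow by transposition.
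\end{proof}

In particular, conditioning on $T_{ij}$ shows that the \emph{defect}
\begin{equation}\label{eq:defect}
R_{ijk}\quad=\quad\xi_{ij}+\xi_{jk}-\xi_{ik}\quad\geq\quad0\qquad(i\leq j\leq k)
\end{equation}
exceeds $L(\varepsilon)$ with probability at most $\varepsilon$. From now on $L=L(1/20)$.

The next lemma says that a rare large fluctuation within a window cannot be hidden by the rest of the product.

\begin{lemma}\label{lem:visible}
Suppose that $p=\Prob{|\xi_n-c|>\lambda}\leq1/20$ for some $c$ and $\lambda$. Then there are constants $w_J$, indexed by the windows $J\subseteq(0,n]$, such that every family $\mathcal J$ of disjoint windows satisfies
\begin{equation}\label{eq:visible}
\sum_{J\in\mathcal J}\Prob{|\xi_J-w_J|>2\lambda+4L}\quad\leq\quad2p\,.
\end{equation}
Moreover, with $L'$ depending only on $\K$,
\begin{equation}\label{eq:visible-steps}
\sum_{j=1}^n\Prob{\log\|g_j\|>4\lambda+L'}\quad\leq\quad2p\,.
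\end{equation}
\end{lemma}

\begin{proof}
For $J=(i,j]$ put $\zeta=\xi_{0i}+\xi_{jn}$, which is independent of $T_J$. Apply Lemma~\ref{lem:align} first to $T_{0i}$ with $h=T_J$, and then to $T_{jn}$ with $h=T_JT_{0i}$. This gives
\[
\Prob{|\xi_n-\xi_J-\zeta|>2L\mid T_J}\quad\leq\quad2/20\,.
\]
Hence $\Prob{|\xi_J+\zeta-c|>\lambda+2L}\leq3/20$. By Fubini's theorem there is a constant $w_J$ with $\Prob{|w_J+\zeta-c|>\lambda+2L}\leq3/20$. Combining the two bounds,
\[
\Prob{|(\xi_n-c)-(\xi_J-w_J)|\leq\lambda+4L\mid T_J}\quad\geq\quad3/4\,.
\]
Let $E_J$ be the event in \eqref{eq:visible} and let $B=\{|\xi_n-c|>\lambda\}$. We have shown that $\Prob{B\cap E_J}\geq\frac34\Prob{E_J}$. The events $E_J$, $J\in\mathcal J$, are independent. If $N$ counts those which occur and $u=\Expect N$, then
\[
\tfrac34u\quad\leq\quad\Expect{N\,;\,B}\quad\leq\quad\sqrt{p(u+u^2)}\,.
\]
Thus $u\leq p/(\frac9{16}-p)\leq2p$, which is \eqref{eq:visible}.

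Choose $L''$ such that $\log\|g\|\leq L''$ has probability at least $1/2$ under every $\mu\in\K$. Since $2p<1/2$, windows of length one have $w_J\leq L''+2\lambda+4L$. Now \eqref{eq:visible-steps} follows with $L'=L''+8L$.
\end{proof}

\section{Growth of the fluctuations}\label{sec:spread}

In this section we assume (S) and (C), still without moments. We begin by excluding products whose norm is deterministic up to a bounded factor. A semigroup analogue is the theorem of \citet{PV} that irreducible semigroups of non-singular matrices with constant spectral radius are conjugate to orthogonal ones.

\begin{lemma}\label{lem:rigid}
There do not exist laws $\mu_1,\mu_2,\ldots\in\K$, a bounded real sequence $(c_j)$ and a constant $\rho$ such that, almost surely,
\[
|\xi_{ij}-(c_{i+1}+\cdots+c_j)|\quad\leq\quad\rho\qquad\text{for all }0\leq i<j\,.
\]
\end{lemma}

\begin{proof}
Suppose they exist. Put $\hat g_j=e^{-c_j}g_j$, and let $\hat T_{ij}$ be the corresponding products, whose norms lie in $[e^{-\rho},e^\rho]$. By Lemma~\ref{lem:align}, the matrices $\mathbb E[\hat T_{ij}^\top\hat T_{ij}]$ and $\mathbb E[\hat T_{ij}\hat T_{ij}^\top]$ have all their eigenvalues in $[\alpha,e^{2\rho}]$, where $\alpha=\frac12e^{-2\rho-2L}$. Along a diagonal subsequence of $n$, the limits $q_j=\lim_n\mathbb E[\hat T_{jn}^\top\hat T_{jn}]$ exist for all $j$. They obey the same eigenvalue bounds, and $q_{j-1}=\mathbb E[\hat g_j^\top q_j\hat g_j]$.

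Let $y_0$ be uniform on the unit sphere and independent of the matrices, and let $\eta_j$ be the law of $y_j=\hat T_{0j}y_0$. Then $|y_j|\leq e^\rho$, and the eigenvalues of $\mathbb E[y_jy_j^\top]$ are at least $\alpha/d$. The sequence $\langle y_j,q_jy_j\rangle$ is a bounded martingale, so its increments tend to zero in $L^2$.

Now let $i\to\infty$ along a subsequence for which $(\mu_{i+j},c_{i+j},q_{i+j},\eta_{i+j})$ converges for every $j$, and denote the limits again by $(\mu_j,c_j,q_j,\eta_j)$. The eigenvalue bounds persist, $\eta_j$ is still the image of $\mu_j\otimes\eta_{j-1}$ under $(g,y)\mapsto\hat gy=e^{-c_j}gy$, and the martingale increments now vanish. By continuity, for all $g\in\supp\mu_j$ and $y\in\supp\eta_{j-1}$,
\begin{equation}\label{eq:exact}
\hat gy\in\supp\eta_j\,,\qquad\langle\hat gy,q_j\hat gy\rangle=\langle y,q_{j-1}y\rangle\,.
\end{equation}

Let $\mathcal E_j$ be the linear span of $\{yy^\top:y\in\supp\eta_j\}$, and put
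\[
\mathcal C_j\quad=\quad\{P\in\mathcal E_j: P\text{ is positive semi-definite},\ \tr(q_jP)=1\}\,.
\]
This set is convex, and it is compact because $q_j$ is positive-definite. It contains a positive-definite matrix, namely a multiple of $\int yy^\top\eta_j(dy)$. By strict concavity of $\log\det$, the determinant has a unique maximizer $P_j$ on $\mathcal C_j$, and $P_j$ is positive-definite.

Let $g\in\supp\mu_j$. By \eqref{eq:exact}, the injective linear map $P\mapsto\hat gP\hat g^\top$ sends $\mathcal E_{j-1}$ into $\mathcal E_j$, and $\tr(q_j\hat gP\hat g^\top)=\tr(q_{j-1}P)$ for $P\in\mathcal E_{j-1}$. So $\dim\mathcal E_j$ is non-decreasing, hence constant for large $j$. For such $j$ the map sends $\mathcal E_{j-1}$ onto $\mathcal E_j$. Both the map and its inverse preserve positive semi-definiteness, so it sends $\mathcal C_{j-1}$ \emph{onto} $\mathcal C_j$. It multiplies determinants by a positive constant. Therefore
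\[
gP_{j-1}g^\top\quad=\quad e^{2c_j}P_j\qquad\text{for all }g\in\supp\mu_j
\]
and all large $j$. This contradicts (C).
\end{proof}

\begin{lemma}\label{lem:unbounded}
For each $\lambda>0$ there is $m$ such that $Q(\xi_n,\lambda)\leq19/20$ for every $\K$-product of length $n\geq m$.
\end{lemma}

\begin{proof}
Otherwise Lemma~\ref{lem:visible} applies, with one fixed $\lambda$, to products of arbitrarily large length $n$. Put $\rho_0=2\lambda+4L$. Each event $|\xi_J-w_J|>\rho_0$ has probability at most $1/10$, and $R_{0ij}>L$ has probability at most $1/20$. It follows that
\[
|w_{(0,j]}-w_{(0,i]}-w_{(i,j]}|\quad\leq\quad3\rho_0+L\qquad(0<i<j\leq n)\,.
\]
Set $a_0=0$, $a_j=w_{(0,j]}$, $\rho=4\rho_0+L$ and $p_{ij}=\Prob{|\xi_{ij}-(a_j-a_i)|>\rho}$. The windows of length $l$ split into at most $l$ families of disjoint windows, so \eqref{eq:visible} gives $\sum_ip_{i,i+l}\leq l/10$. In particular $p_{j-1,j}\leq1/10$, so tightness of $\K$ bounds $c_j=a_j-a_{j-1}$ independently of $j$ and $n$.

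Given $h$, take such a product with $n\geq h^5$. Averaging over $u\in\{0,\ldots,n-h\}$ yields a value of $u$ for which
\[
\sum_{u\leq i<j\leq u+h}p_{ij}\quad\leq\quad\frac{h^3}{n-h+1}\,.
\]
Let $h\to\infty$ along a subsequence for which $(\mu_{u+j},c_{u+j})$ converges for every $j\geq1$. By the portmanteau theorem, the limit has the property excluded by Lemma~\ref{lem:rigid}.
\end{proof}

To obtain a rate we use the Kolmogorov--Rogozin inequality \citep{Rog}. It provides an absolute constant $C_0$ such that, for independent real $\zeta_1,\ldots,\zeta_k$ and $0<\lambda\leq\Lambda$,
\[
Q(\zeta_1+\cdots+\zeta_k,\Lambda)\quad\leq\quad C_0\,\frac\Lambda\lambda\,\Big(\sum_i(1-Q(\zeta_i,\lambda))\Big)^{-1/2}\,.
\]

\begin{theorem}\label{thm:spread}
Suppose that \textup{(S)} and \textup{(C)} hold, and let $0<\beta<1/2$. There are $c>0$ and $m$ such that $Q(\xi_n,cn^\beta)\leq19/20$ for every $\K$-product of length $n\geq m$.
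\end{theorem}

\begin{proof}
Fix $k\geq2$ with $2C_0\sqrt{20}\,k^{\beta-1/2}\leq1/2$, and put $\lambda_0=kL(1/(4k))$. Suppose, for some $\lambda\geq\lambda_0$ and $m$, that $Q(\xi_n,\lambda)\leq19/20$ for all products of length $n\geq m$.

Cut a product of length $n\geq km$ into $k$ windows of length at least $m$, and let $S$ be the sum of their logarithmic norms. The Kolmogorov--Rogozin inequality gives $Q(S,2k^\beta\lambda)\leq1/2$. The difference $S-\xi_n$ is a sum of $k-1$ defects, so it lies in $[0,\lambda_0]$ with probability at least $3/4$. Hence $Q(\xi_n,k^\beta\lambda)\leq3/4$, and the supposition holds for the pair $(k^\beta\lambda,km)$.

Lemma~\ref{lem:unbounded} starts this induction at $\lambda=\lambda_0$, and the theorem follows.
\end{proof}

\section{An interlude without matrices}\label{sec:interlude}

Two general facts are needed. The first converts bounds in probability into bounds in $L^2$. It combines the arguments of Ottaviani and of \citet{HJ}; we give the proof because our increments are not independent.

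\begin{lemma}\label{lem:maximal}
Let $0=U_0,U_1,\ldots,U_n$ be real and adapted to a filtration $(\mathcal F_j)$, with $\max_j|U_j-U_{j-1}|\leq H\in L^2$. Suppose that $\Prob{|U_n-U_j|>\lambda\mid\mathcal F_j}\leq1/17$ almost surely, for each $j$. Then $U^*=\max_j|U_j|$ satisfies
\[
\Ltwo{U^*}\leq4\lambda+4\Ltwo H\,,\qquad\Ltwo{(U^*-A\lambda)_+}\leq\frac{16\lambda}A+4\Ltwo H\quad(A\geq2)\,.
\]
\end{lemma}

\begin{proof}
Fix $j$ and stop at the first $i\geq j$ with $|U_i-U_j|>2\lambda$. If there is such an $i$, then $|U_n-U_j|>\lambda$ with conditional probability at least $16/17$. Therefore
\[
\Prob{\max_{i\geq j}|U_i-U_j|>2\lambda\;\Big|\;\mathcal F_j}\quad\leq\quad\frac1{16}\,.
\]
Next, for $t\geq0$, stop at the first $j$ with $|U_j|>t$. At that time $|U_j|\leq t+H$, so
\[
\Prob{U^*>2t+2\lambda}\quad\leq\quad\tfrac1{16}\Prob{U^*>t}+\Prob{H>t}\,.
\]
Put $G(a)=\Ltwo{(U^*-a)_+}$, which is finite since $U^*\leq nH$. Integrating the last inequality against $2(t-a)\,dt$ over $t>a\geq0$ gives
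\[
G(2a+2\lambda)\quad\leq\quad\tfrac12G(a)+2\Ltwo H\,.
\]
The case $a=0$, together with $G(0)\leq2\lambda+G(2\lambda)$, gives the first bound. Iteration then gives $G(2^{m+1}\lambda)\leq2^{2-m}\lambda+4\Ltwo H$ for $m\geq0$. Choose $m$ with $2^{m+1}\leq A<2^{m+2}$.
\end{proof}

The second fact is the central approximation theorem of \citet[Section~4]{KL}, which we need for triangular arrays.

\begin{theorem}[Kendall and Le]\label{thm:KL}
For each $n$ let $Z_{n,1},\ldots,Z_{n,k_n}$ be independent centred random vectors in $\R^r$, with $0<\phi_n=\sum_i\Expect{|Z_{n,i}|^2}<\infty$. Suppose that, for each $\varepsilon>0$,
\[
\frac1{\phi_n}\sum_i\Expect{|Z_{n,i}|^2\,;\,|Z_{n,i}|^2>\varepsilon\phi_n}\quad\to\quad0\,.
\]
If $\Sigma_n$ is the covariance matrix of $S_n=\phi_n^{-1/2}\sum_iZ_{n,i}$, then $\widetilde W_1(S_n,N(0,\Sigma_n))\to0$.
\end{theorem}

\citeauthor{KL} state this for a single sequence of vectors. For arrays, note that $\tr\Sigma_n=1$, so every subsequence has a further subsequence along which $\Sigma_n$ converges. Along the latter the classical Lindeberg theorem applies to each linear functional of $S_n$.

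\section{Central limit theory for products of random matrices}\label{sec:clt}

We now treat several norms at once. Let $\K$ be a weakly compact set of laws on $\SL(d_1,\R)\times\cdots\times\SL(d_r,\R)$, and \emph{assume throughout that \textup{(S)} holds in each of the $r$ coordinates}. The case $r=1$ is that of the preceding sections. Now $\xi_{ij}\in\R^r$ denotes the vector of logarithmic norms of the coordinates of $T_{ij}$, and $R_{ijk}\in\R^r$ is defined as in \eqref{eq:defect}. Put $Y_j=\xi_{j-1,j}$, suppose that $\Expect{|Y_j|^2}<\infty$ for each $j$, and write
\[
Y^*_{ab}=\max_{a<j\leq b}|Y_j|\,,\qquad X_{ij}=\xi_{ij}-\Expect{\xi_{ij}}\,,\qquad s_{ij}^2=\Expect{|X_{ij}|^2}\,.
\]
Abbreviate $X_n=X_{0n}$ and $s_n=s_{0n}$, and let $V_n$ be the covariance matrix of $X_n/s_n$, which has unit trace. The letter $C$ denotes constants that do not depend on the lengths or on the choice of laws from $\K$. All the proofs allow $\mu_1,\ldots,\mu_n$ to depend on $n$.

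\begin{lemma}\label{lem:L2}
There is a constant $C_1$ such that $D=C_1(1+\Ltwo{Y^*_{ab}})$ has the following properties whenever $a\leq i\leq j\leq k\leq b$.
\begin{enumerate}
\item In each coordinate, $\Ltwo{\Delta(x,T_{ij})}\leq D$ for every unit vector $x$.
\item $\Ltwo{R_{ijk}}\leq D$, and $\Ltwo{\xi_{ij}-\xi_{i,j-1}}\leq D$ if $i<j$.
\item $\big|s_{ik}-(s_{ij}^2+s_{jk}^2)^{1/2}\big|\leq D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work in one coordinate, of dimension $d$. For unit vectors $x$, $y$ consider
\[
U_t\quad=\quad\log|T_{it}y|-\log|T_{it}x|\,,\qquad i\leq t\leq j\,.
\]
By \eqref{eq:step} its increments are bounded by $dY^*_{ab}$. If $x_t$, $y_t$ are the unit vectors along $T_{it}x$, $T_{it}y$, then
\[
U_j-U_t\quad=\quad\Delta(x_t,T_{tj})-\Delta(y_t,T_{tj})\,,
\]
and $T_{tj}$ is independent of the factors up to time $t$. So Lemmas~\ref{lem:align} and~\ref{lem:maximal} apply with $\lambda=L(1/34)$. Since $\|T\|\leq\sqrt d\,\max_u|Te_u|$, letting $y$ run through the standard basis proves the first claim.

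Conditionally on $T_{ij}$, each coordinate of $R_{ijk}$ is at most $\Delta(x,T_{jk})$ for a fixed $x$, as in the proof of Lemma~\ref{lem:align}. This and \eqref{eq:step} give the second claim, after enlarging $C_1$. The third follows because $X_{ij}$ and $X_{jk}$ are independent.
\end{proof}

\begin{theorem}[Lindeberg central approximation theorem for matrix products]\label{thm:lindeberg}
Suppose that $s_n\to\infty$ and that, for each $\varepsilon>0$,
\begin{equation}\label{eq:lindeberg}
\frac1{s_n^2}\sum_{j=1}^n\Expect{|Y_j|^2\,;\,|Y_j|>\varepsilon s_n}\quad\to\quad0\,.
\end{equation}
Then
\begin{equation}\label{eq:approx}
\widetilde W_1\left(\frac{\xi_n-\Expect{\xi_n}}{s_n},\,N(0,V_n)\right)\quad\to\quad0\,.
\end{equation}
\end{theorem}

\begin{proof}
Write $s=s_n$, and let $D$ be given by Lemma~\ref{lem:L2} for the window $(0,n]$. Since
\[
\Expect{(Y^*_{0n})^2}\quad\leq\quad\varepsilon^2s^2+\sum_j\Expect{|Y_j|^2\,;\,|Y_j|>\varepsilon s}\,,
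\]
we have $D/s\to0$. Choose integers $k=k_n\to\infty$ with $kD/s\to0$.

We cut the product according to the growth of the trace. Put $t_0=0$, and let $t_u$ be the first $j\in(t_{u-1},n]$ with $s_{t_{u-1},j}\geq s/\sqrt k$, or $n$ if there is none. Stop on reaching $n$. Let $Z_u=X_{t_{u-1},t_u}$; these vectors are independent and centred. Each cut costs one defect, so
\begin{equation}\label{eq:blocks}
\Ltwo{X_{0,t_v}-(Z_1+\cdots+Z_v)}\quad\leq\quad vD\,.
\end{equation}
If $2k$ blocks reached the threshold $s/\sqrt k$, then $s_{0,t_{2k}}\geq\sqrt2\,s-2kD$. But $s_{0,t_{2k}}\leq s+D$ by Lemma~\ref{lem:L2}. So, for large $n$, there are at most $2k$ blocks, and \eqref{eq:blocks} shows that $X_n-\sum_uZ_u$ is $o(s)$ in $L^2$. In particular $\phi_n=\sum_u\Expect{|Z_u|^2}\sim s^2$, and the covariance matrix of $\phi_n^{-1/2}\sum_uZ_u$ differs from $V_n$ by $o(1)$. By Theorem~\ref{thm:KL}, it remains to verify Lindeberg's condition for the $Z_u$.

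Let $(a,b]$ be one of the blocks. By Lemma~\ref{lem:L2} and the choice of $b$, we have $s_{ab}\leq s/\sqrt k+D$, and so $s_{jb}\leq s/\sqrt k+2D$ for $a\leq j\leq b$. Work in one coordinate, fix a unit vector $x$, and put
\[
U_j\quad=\quad\log|T_{aj}x|-\Expect{\xi_{aj}}\,,\qquad a\leq j\leq b\,.
\]
Its increments are bounded by $H=dY^*_{0n}+D$, and $\Ltwo H\leq CD$. With $x_j$ the unit vector along $T_{aj}x$,
\[
U_b-U_j\quad=\quad X_{jb}-\Delta(x_j,T_{jb})+\Expect{R_{ajb}}\,.
\]
Conditionally on the factors up to time $j$, this has $L^2$ norm at most $s/\sqrt k+4D$, which is at most $2s/\sqrt k$ for large $n$. By Chebyshev's inequality, Lemma~\ref{lem:maximal} applies with $\lambda=10s/\sqrt k$. Given $\varepsilon>0$, use it with $A\lambda=\varepsilon s/(2r)$, noting that $A\to\infty$. The chosen coordinate of $X_{ab}$ equals $U_b+\Delta(x,T_{ab})$. Summing over coordinates therefore gives
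\[
\Ltwo{(|Z_u|-\varepsilon s/2)_+}\quad\leq\quad C\left(\frac s{\varepsilon k}+D\right)\,.
\]
Finally $|Z_u|\leq2(|Z_u|-\varepsilon s/2)$ when $|Z_u|>\varepsilon s$, so
\[
\frac1{s^2}\sum_u\Expect{|Z_u|^2\,;\,|Z_u|>\varepsilon s}\quad\leq\quad C\left(\frac1{\varepsilon^2k}+\frac{kD^2}{s^2}\right)\quad\to\quad0\,.\qedhere
\]
\end{proof}

\begin{theorem}[Feller converse]\label{thm:feller}
If $s_n\to\infty$ and \eqref{eq:approx} holds, then so does \eqref{eq:lindeberg}.
\end{theorem}

\begin{proof}
By passing to subsequences we may assume that $V_n\to V$. Then $X_n/s_n$ converges weakly to $N(0,V)$. Since $\tr V=1$, the second moments converge as well, so $|X_n|^2/s_n^2$ is uniformly integrable.

Work in one coordinate, and put $M_n=\max_{j\leq n}\log\|g_j\|$. For $\lambda\geq5s_n$, Chebyshev's inequality allows us to use \eqref{eq:visible-steps}, which gives
\[
\Prob{M_n>4\lambda+L'}\quad\leq\quad2\,\Prob{|X_n|>\lambda}\,.
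\]
Hence $M_n^2/s_n^2$ is uniformly integrable.

We claim that $M_n/s_n\to0$ in probability. If not, there are $\varepsilon,c>0$ and a subsequence along which $\sum_{j\leq n}\Prob{\log\|g_j\|>\varepsilon s_n}\geq c$. The terms of this sum tend to zero uniformly, by tightness of $\K$. So for any fixed $k$, and large $n$, we can cut $(0,n]$ into windows $J_1,\ldots,J_k$ which each contribute at least $c/(2k)$.

The difference $\xi_n-\sum_u\xi_{J_u}$ is bounded in probability. So the sum of the independent variables $\xi_{J_u}/s_n$, after centring, converges to a normal law of variance at most one. By symmetrization, the individual terms are tight when centred at their medians, and we may assume that they converge. By Cram\'er's decomposition theorem \citep[XV.8]{Fel} their limits are normal, possibly degenerate. One of them, belonging to $J=J_u$ say, has variance at most $1/k$. Thus for suitable constants $c_n$,
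\[
\limsup_n\,\Prob{|\xi_J-c_n|>\varepsilon s_n/5}\quad\leq\quad2e^{-k\varepsilon^2/50}\,.
\]
If $k$ is large, \eqref{eq:visible-steps} applies to $T_J$ with $\lambda=\varepsilon s_n/5$. It yields $c/(2k)\leq4e^{-k\varepsilon^2/50}$, which is false for large $k$. This proves the claim.

It follows that $\Ltwo{M_n}=o(s_n)$ in every coordinate, so $\Ltwo{Y^*_{0n}}=o(s_n)$. Considering the events on which exactly one $|Y_j|$ exceeds $\varepsilon s_n$, we find
\[
\Prob{Y^*_{0n}\leq\varepsilon s_n}\sum_j\Expect{|Y_j|^2\,;\,|Y_j|>\varepsilon s_n}\quad\leq\quad\Expect{(Y^*_{0n})^2}\,,
\]
and \eqref{eq:lindeberg} follows.
\end{proof}

We can now prove the result announced in the introduction.

\begin{theorem}\label{thm:clt}
Suppose that \textup{(S)} holds in each coordinate and \textup{(C)} in at least one. Suppose also that, for some $\gamma>2$, the moment $\Expect{|Y_1|^\gamma}$ is bounded as $\mu_1$ ranges over $\K$. Then there are $c,C>0$ and $n_0$ such that every $\K$-product of length $n\geq n_0$ satisfies
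\[
cn\quad\leq\quad s_n^2\quad\leq\quad Cn\,,
\]
and \eqref{eq:approx} holds uniformly over $\K$-products. In particular, when $r=1$,
\[
\frac{\log\|T_n\|-\Expect{\log\|T_n\|}}{s_n}\quad\overset d\longrightarrow\quad N(0,1)\,.
\]
\end{theorem}

\begin{proof}
On a window of length $n$, the quantity $D$ of Lemma~\ref{lem:L2} is at most $Cn^{1/\gamma}$. Let $a_m$ and $b_m$ be the infimum and supremum of $s_n/\sqrt n$ over all $\K$-products with $2^m\leq n\leq2^{m+1}$. Cut a product into two nearly equal halves and apply the third part of Lemma~\ref{lem:L2}. With $\theta=\frac12-\frac1\gamma>0$, this gives
\[
a_{m+1}\geq a_m-C2^{-m\theta}\,,\qquad b_{m+1}\leq b_m+C2^{-m\theta}\,.
\]
As $b_0$ is finite, the $b_m$ are bounded.

Choose $\beta\in(1/\gamma,1/2)$. Theorem~\ref{thm:spread}, applied in a coordinate satisfying (C), gives $s_n\geq c'n^\beta$ for large $n$. Hence $a_m\geq c''2^{-m(1/2-\beta)}$ for large $m$. Since $\frac12-\beta<\theta$, there is $m_0$ with $a_{m_0}>2C\sum_{m\geq m_0}2^{-m\theta}$. Then $a_m\geq a_{m_0}/2$ for all $m\geq m_0$.

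The left-hand side of \eqref{eq:lindeberg} is at most $C\varepsilon^{2-\gamma}ns_n^{-\gamma}$, which tends to zero. So Theorem~\ref{thm:lindeberg} applies. The convergence is uniform because the laws may be chosen to depend on $n$.
\end{proof}

\begin{remark}
Let $r=1$. By Lemmas~\ref{lem:hyperplane} and~\ref{lem:align}, the same limit holds, with the same centring and scaling, for $\log|T_nx|$ and for $\log|\langle f,T_nx\rangle|$, where $x$, $f$ are any non-zero vectors.
\end{remark}

We close with some special cases and examples. For a law $\mu$ let $\Gamma_\mu$ be the Zariski closure of the group generated by $\{g^{-1}g':g,g'\in\supp\mu\}$. If $\mu$ moves a finite collection of subspaces or an ellipsoid deterministically, then $\Gamma_\mu$ preserves it. So (S) and (C) hold, with $\ell=1$, whenever each $\Gamma_\mu$ is non-compact and has an identity component which acts irreducibly.

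Take as coordinates the exterior powers $\wedge^kg$, for $1\leq k<d$. Their logarithmic norms are the partial sums of the vector $\kappa(g)$ of logarithms of singular values, listed in decreasing order. Theorem~\ref{thm:clt} then gives the following.

\begin{corollary}
Let $\K$ be a weakly compact set of laws on $\SL(d,\R)$ with $\Gamma_\mu=\SL(d,\R)$ for every $\mu\in\K$, and with $\sup_{\mu\in\K}\int(\log\|g\|)^\gamma\mu(dg)<\infty$ for some $\gamma>2$. Then the covariance matrix $\Sigma_n$ of $\kappa(T_n)$ has trace of exact order $n$, and
\[
\widetilde W_1\left(\frac{\kappa(T_n)-\Expect{\kappa(T_n)}}{\sqrt n},\,N(0,\Sigma_n/n)\right)\quad\to\quad0\,.
\]
\end{corollary}

The criterion also covers laws with $\Gamma_\mu=\SL(m,\mathbb C)\subset\SL(2m,\R)$, $m\geq2$, for which the two largest singular values of $T_n$ are always equal. In the theorem for $\log\|T_n\|$ such laws may be interleaved arbitrarily with Zariski dense ones.

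Neither (S) nor (C) can be omitted from Theorem~\ref{thm:clt}. For block-diagonal matrices made of two independent copies of a non-degenerate identically distributed sequence in $\SL(2,\R)$, the limit is the maximum of two independent normal variables. If (S) holds and (C) fails, then for every $n$ there is a $\K$-product for which $\|T_nP^{1/2}\|$ is non-random for some positive-definite $P$. By Lemma~\ref{lem:align}, $\log\|T_n\|$ then lies in an interval of length $L(\varepsilon)$ with probability at least $1-\varepsilon$.

Nor can $\gamma>2$ be replaced by $\gamma=2$. Let $\mu$ be a finitely supported law on matrices in $\SL(2,\R)$ with positive entries, satisfying (S) and (C). Let $h\in\supp\mu$ have largest eigenvalue $e^\tau$, so that $\tau>0$. Let $\K$ consist of $\mu$ and the laws
\[
\mu^{(n)}\quad=\quad(1-\tfrac1n)\mu+\tfrac1n\,\delta_{h^{\lfloor\sqrt n\rfloor}}\,,\qquad n\geq2\,.
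\]
This set is compact, satisfies (S) and (C), and has bounded second logarithmic moments. Consider $n$ factors of law $\mu^{(n)}$. The number of exceptional factors is asymptotically Poisson of mean one. By positivity all defects are bounded, so each exceptional factor contributes $\tau\sqrt n+O(1)$. The stretches between them obey the central limit theorem for identically distributed factors. Thus $\xi_n/\sqrt n$, after centring, converges to a normal variable plus $\tau$ times an independent Poisson variable. Concatenating such products, with rapidly increasing lengths, gives a single sequence with no normal limit.

One borderline case is not decided here. We do not know whether uniform integrability of $(\log\|g\|)^2$ over $\K$ can replace the moment of order $\gamma>2$ in Theorem~\ref{thm:clt}. By Theorem~\ref{thm:lindeberg}, the central limit theorem would follow from the lower bound $s_n^2\geq cn$ in that case.

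\end{document}
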